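\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\hL}{\widehat L}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{One force, one solution for a Hamilton--Jacobi equation with a time dependent random potential, in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Hamilton--Jacobi (inviscid Burgers) equation on $\R^d$ driven by independent Poisson kicks, a model for the heat equation with a very large time dependent random potential. We show that in every dimension, and for every asymptotic slope, it has exactly one stationary solution. This solution is a function of the past of the potential, and it attracts all initial data with that slope. Results of this kind were known for $d=1$, where the proofs rely on the ordering of paths in the plane. We show instead that infinitely many time scales contain a bottleneck through which all optimal paths must pass.
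\end{abstract}

\section{Introduction}

We are interested in the behaviour at large times of the Hamilton--Jacobi equation
\begin{equation}\label{eq}
\frac{\partial h}{\partial t}(t,x)=\frac12|\nabla h(t,x)|^2+\sum_{k\in\Z}\delta(t-k)V_k(x),\quad x\in\R^d,
\end{equation}
where $d\ge1$ is arbitrary. The kicks $V_k$ are independent. Each is built from a Poisson process on $\R^d\times[0,1]$ with intensity $f(\omega)\,dx\,d\omega$, where $f$ is continuous, nonnegative and not identically zero. We set $V_k(x)=\omega$ if $(x,\omega)$ is a point of this process, and $V_k(x)=0$ otherwise. In the first case we call $(k,x)$ a \emph{site} and $\omega$ its \emph{mark}. Writing $h(k,\cdot)$ for the solution just before the $k$th kick, we understand \eqref{eq} as
\begin{equation}\label{step}
h(k+1,y)=\sup_{x\in\R^d}\Big\{h(k,x)+V_k(x)-\frac12|y-x|^2\Big\}.
\end{equation}
The field $-\nabla h$ then solves the forced inviscid Burgers equation.

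Equations of this type describe the large potential regime of
\[
\frac{\partial u^\eps}{\partial t}=\frac12\Delta u^\eps+\eps^{-\gamma}c\Big(\frac t{\eps^\alpha},\frac x{\eps^\beta}\Big)u^\eps .
\]
Pardoux and Piatnitski \cite{PP}, followed by \cite{HPP}, homogenized this equation for $d=1$, with $\gamma$ chosen so that the potential is weak on the scale of its oscillations. If instead $\alpha>2\beta$ and $\gamma=2(\alpha-\beta)$, then in the fast variables $\eps^{\alpha-2\beta}\log u^\eps$ solves a Hamilton--Jacobi equation with forcing $c$ and vanishing viscosity. No perturbative construction of a corrector is then available. The basic question is whether there is a stationary solution, and whether the potential determines it.

We answer this question for \eqref{step} in Theorem \ref{main}. For every $v\in\R^d$ there is a solution $H_v$, defined at all times up to additive constants, with stationary increments and with $H_v(k,x)=v\cdot x+o(|x|)$. It depends only on the kicks before time $k$. The solution started at time $-T$ from any continuous $g(x)=v\cdot x+o(|x|)$ has the same increments as $H_v$ on any given bounded set, once $T$ is large. In particular there is exactly one invariant measure for each slope. This is the ``one force, one solution'' principle, which Bakhtin and Khanin \cite{BK} conjectured for random Hamilton--Jacobi equations in all dimensions.

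The mechanism is as follows. The solution at time $0$ is read off optimal paths coming from the far past, and two initial conditions give the same increments as soon as these paths meet. For $d\ge2$ topology does not force them to meet. However, at suitable time scales a slab contains, with probability bounded below, a path much better than any pair of disjoint paths. All optimal paths then intersect in that slab, and distinct slabs are independent. To find such scales we must first prove that the action fluctuates at least like a power of time.

Our proof uses the absence of viscosity, and the fact that the potential is carried by points with continuous marks. It does not cover smooth potentials or a fixed positive viscosity, and it gives no rate of convergence.

On the torus the principle is due to \cite{EKMS} and \cite{IK}. On the line it was proved by Bakhtin, Cator and Khanin \cite{BCK} for Poisson forcing, which is the work closest to ours, and by Bakhtin \cite{Ba} for smooth kicks. See \cite{BL} and \cite{DGR} for positive viscosity. For $d\ge3$ and weak disorder, see Kifer \cite{Ki}. Dunlap \cite{Du} obtained existence of invariant measures for the viscous equation when $d=2,3$. Alexander \cite{Al2} proved a weaker bundling property of first passage geodesics in all dimensions, under unverified hypotheses.

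We borrow several ideas. The straightness argument is Newman's \cite{Ne}. Lemma \ref{mass} is in the spirit of \cite{Al} and \cite{CV}. Record scales are used in \cite{BSS}, the BK inequality for disjoint geodesics in \cite{BHS}, and confluence through independent scales in \cite{GM}. The lower bounds on fluctuations in \cite{NP}, \cite{Ch} and \cite{El} are planar, and we need a different argument. It resamples given a noisy observation, as in stochastic localization \cite{Eld}, and exchanges parts of two samples, as in cluster swapping \cite{Sh}.

Section 2 recalls the variational formula for the solution and gives first estimates. Section 3 contains a criterion for polynomial fluctuations and applies it to the action. In Section 4 we prove that optimal paths of slope $0$ coalesce. Section 5 deals with an arbitrary slope and contains the main theorem.

\section{The Lax--Oleinik formula}

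For integers $s<t$, the action of a path $\gamma=(\gamma_s,\dots,\gamma_t)$ in $\R^d$ is
\[
\mathcal A(\gamma)=\sum_{s<k<t}V_k(\gamma_k)-\frac12\sum_{s\le k<t}|\gamma_{k+1}-\gamma_k|^2 .
\]
Let $L(s,x;t,y)$ be the maximal action of a path from $(s,x)$ to $(t,y)$. A maximizer is called a \emph{geodesic}. Iterating \eqref{step} gives
\begin{equation}\label{LO}
h(t,y)=\sup_x\{h(s,x)+V_s(x)+L(s,x;t,y)\}.
\end{equation}
A geodesic is straight between the sites it visits. Since the marks have a density, a.s.\ any two sites are joined by only one geodesic.

By superadditivity, $\lambda=\lim_n EL(0,0;n,0)/n=\sup_n EL(0,0;n,0)/n$ exists, and $0<\lambda\le1$. We set
\[
\hL(s,x;t,y)=L(s,x;t,y)+\frac{|y-x|^2}{2(t-s)}-\lambda(t-s),\qquad X_n=\hL(0,0;n,0).
\]
The field $\hL$ is continuous in $(x,y)$, and $|\hL|\le t-s$. Its law is invariant under time shifts, time reversal, and the \emph{shears} $(k,x)\mapsto(k,x+a+kv)$. Let $s<r<t$, and let $\bar z$ be the position at time $r$ of the straight path from $(s,x)$ to $(t,y)$. For every $z$,
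\begin{equation}\label{three}
\hL(s,x;t,y)-\hL(s,x;r,z)-\hL(r,z;t,y)+\frac12\Big(\frac1{r-s}+\frac1{t-r}\Big)|z-\bar z|^2\ge0 .
\end{equation}
The left side is at most $1$ if $(r,z)$ lies on a geodesic from $(s,x)$ to $(t,y)$.

For $\theta>0$ we define
\[
D(n)=-EX_n\ge0,\qquad \Lambda_n(\theta)=\log Ee^{\theta X_n},\qquad G(\theta)=\lim_n\frac{\Lambda_n(\theta)}n=\sup_n\frac{\Lambda_n(\theta)}n .
\]
The limit exists by superadditivity. By Jensen's inequality, $G\ge0$ and $G(\theta)/\theta$ is nondecreasing. We measure the size of $X_n$ by
\[
\rho(n)=\inf\{a>0:\ Ee^{|X_n|/a}\le2\}.
\]
Note that $D(n)\le\rho(n)$ and $\rho(1)=\lambda/\log2$. Unless stated otherwise, the constants $c,C$ depend only on $d$ and $f$.

\begin{lemma}\label{mass}
Let $1\le s\le n$ and $\theta>0$. If $Q,Q'$ are cubes of side $r$ and $\widehat Y=\sup_{x\in Q,\,y\in Q'}\hL(0,x;n,y)$, then
\begin{equation}\label{sup}
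\log Ee^{\theta\widehat Y}\le\Lambda_{n+2s}(\theta)+\theta\big(2D(s)+Cr^2/s\big).
\end{equation}
Moreover
\begin{equation}\label{Glow}
nG(\theta)\le\Lambda_{n+2s}(\theta)+\theta\big(2D(s)+1\big)+C\log(2n/s).
\end{equation}
\end{lemma}

\begin{proof}
After a shear, both cubes are centered at $0$. If $(x,y)$ realizes $\widehat Y$, then
\begin{equation}\label{ext}
\hL(-s,0;n+s,0)\ge\widehat Y+\hL(-s,0;0,x)+\hL(n,y;n+s,0)-Cr^2/s .
\end{equation}
Given the kicks at times in $(0,n)$, the two middle terms on the right are distributed as $X_s$. So \eqref{sup} follows from Jensen's inequality.

Now tile $\R^d$ by cubes of side $r=\sqrt{s/\theta}$, and let $Q_0$ be one of them. Sum over the sequence of cubes that the geodesic from $(0,0)$ to $(jn,0)$ visits at the multiples of $n$. By independence,
\[
Ee^{\theta X_{jn}}\le\Big(e^\theta\,Ee^{\theta\widehat Y}\sum_Qe^{-\theta\,{\rm dist}(Q_0,Q)^2/2n}\Big)^j .
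\]
The sum over $Q$ is at most $C(n/s)^{d/2}$. Letting $j\to\infty$ and using \eqref{sup}, we get \eqref{Glow}.
\end{proof}

Changing one kick changes $X_n$ by at most $1$. The bounded differences inequality \cite{McD} therefore gives
\begin{equation}\label{mcd}
\log Ee^{\theta(X_n+D(n))}\le n\theta^2/8,\quad\theta\in\R .
\end{equation}
Together with \eqref{Glow} for $s=1$ and $\theta=n^{-1/2}$, this yields $D(n)\le C\sqrt n\log(2n)$. Hence
\begin{equation}\label{upper}
\rho(n)\le C\sqrt n\,\log(2n).
\end{equation}

\section{A criterion for polynomial fluctuations}

We also need a lower bound on $\rho(n)$. Given a geodesic and the marks off it, the marks on it are independent variables conditioned on lower bounds for their sums over intervals. In this section we bound the fluctuations of such a system from below.

Let $\varphi$ be a log-concave probability density on $\R$. We denote by $\pi$ the product measure with marginals $\varphi$, in any dimension. An interval $e$ of $\{1,\dots,n\}$ is called a \emph{wall}, and we write $w(e)=\sum_{s\in e}w_s$. Given numbers $c_e\in[-\infty,\infty)$, let
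\[
\K=\{w\in\R^n:\ w(e)\ge c_e\text{ for every wall }e\}.
\]
We assume $\pi(\K)>0$ and put $\nu=\pi(\cdot\,|\,\K)$.

\begin{proposition}\label{crit}
For every $\kappa\ge1$ there are $\zeta\in(0,1/16]$ and $n_0$ with the following property. Suppose that $n\ge n_0$ and that
\begin{itemize}
\item[(i)] $\int\big(1-\varphi(w_s+u)/\varphi(w_s)\big)_+\,d\nu\le Mu$ for all $s$ and all $u>0$;
\item[(ii)] for each $1\le b<n$, the set $\K$ is contained, up to a $\pi$-null set, in a product $\K_-\times\K_+\subset\R^b\times\R^{n-b}$ with $\pi(\K_-\times\K_+)\le n^\kappa\pi(\K)$.
\end{itemize}
Then the density of $W=w_1+\dots+w_n$ under $\nu$ is at most $2Mn^{-\zeta/2}$.
\end{proposition}

The proof uses three lemmas. In it, $C$ denotes absolute constants.

We begin with some reductions. By Pr\'ekopa's theorem \cite{Pr}, marginals of log-concave functions are log-concave. So the density $F$ of $W$ is log-concave. Its hazard rates on both sides are monotone, whence $\sup F\le2F(\mathrm{med})$, where $\mathrm{med}$ is the median. We replace $c_{[1,n]}$ by $\mathrm{med}$, which at most doubles the bounds in (i) and (ii). We then rescale $w$ so that $2M=1$. As $\K$ is an increasing set, (i) now says that translating $\nu$ by $u$ in one coordinate changes it by at most $|u|$ in total variation.

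For a vector $y=(y_e)$, let $\K(y)=\{w:\ w(e)+y_e\ge c_e\text{ for every }e\}$. Again by Pr\'ekopa's theorem, $\log\pi(\K(y))$ is concave in $y$. It is nondecreasing, and finite near $0$. Let $\mu=(\mu_e)$ be a supergradient at $0$. Then $\mu_e\ge0$, and for $y$ of any sign
\begin{equation}\label{load}
\pi(\K(y))\le\pi(\K)\,e^{\mu\cdot y}.
\end{equation}
We view $\mu$ as a measure on walls, and put $\Theta(J)=\mu\{e:\ e\supset J\}$. Let $\mathbf e_s$ be the basis vectors of $\R^n$. Since $1-u\le\nu(w-u\mathbf e_s\in\K)\le e^{-u\Theta(\{s\})}$ for all $u>0$, we have $\Theta\le1$. Also $\Theta([1,n])=2F(\mathrm{med})$. It therefore suffices to derive a contradiction from
\begin{equation}\label{contra}
\Theta([1,n])>n^{-\zeta/2}.
\end{equation}

Call an interval $J$ a \emph{window} if $\Theta(J')|J'|^\zeta\le\Theta(J)|J|^\zeta$ for all intervals $J'\subset J$. For a window we put $p=\zeta\Theta(J)$. As $x^\zeta-1\le C\zeta x^{1/8}$ for $x\ge1$,
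\begin{equation}\label{win}
\mu\{e:\ e\supset J',\ e\not\supset J\}\le Cp\,(|J|/|J'|)^{1/8},\quad J'\subset J .
\end{equation}
Let $r$ be the power of $2$ with $|J|/14<r\le|J|/7$. Split $J$ into seven consecutive parts, the first six of length $r$. We denote the second part by $I$, so that the sixth is $I+4r$, and we call the fourth the \emph{core}. A wall \emph{cuts} $J$ if it meets $I$ or $I+4r$ without containing $J$. A wall that cuts $J$ and meets the core contains the third or the fifth part. So by \eqref{win},
\begin{equation}\label{core}
\mu\{e:\ e\text{ cuts }J\text{ and meets its core}\}\le Cp .
\end{equation}

\begin{lemma}\label{nest}
Let $m=\lceil\log n/(4\log56)\rceil$. There are windows $J_1,\dots,J_m$ of length at least $n^{1/4}$, each contained in the core of the previous one, such that
\[
\sum_{i<j}2^{j-i}\mu(E_{ij})\le Cp_j\quad\text{for every }j,
\]
where $E_{ij}$ is the set of walls that cut both $J_i$ and $J_j$.
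\end{lemma}

\begin{proof}
Let $J_1$ maximize $\Theta(J)|J|^\zeta$ over all intervals. Given $J_1,\dots,J_j$, define for $J'$ in the core of $J_j$
\[
\Sigma_j(J')=\sum_{i\le j}2^{j-i}\mu\{e:\ e\text{ cuts }J_i\text{ and has an endpoint in }J'\}.
\]
This is additive in $J'$, because such a wall has only one endpoint in the core of $J_i$. Let $\Sigma_j$ be its value on the whole core. Choose a quarter of the core on which it is at most $\Sigma_j/4$, and let $J_{j+1}$ maximize $\Theta(J)|J|^\zeta$ among the subintervals of that quarter.

At each step $\Theta(J)|J|^\zeta$ is divided by at most $56^\zeta$. By \eqref{contra} it stays above $n^{\zeta/4}$, and so $|J_j|\ge n^{1/4}$. By \eqref{core}, $\Sigma_1\le Cp_1$ and $\Sigma_{j+1}\le\Sigma_j/2+Cp_{j+1}$. The $p_j$ are nondecreasing, so $\Sigma_j\le2Cp_j$. Finally, a wall that cuts $J_j$ has an endpoint in $J_j$. Hence the sum in the statement is at most $2\Sigma_{j-1}$.
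\end{proof}

Let $\alpha>0$ be a small absolute constant, and put $a_i=\alpha/p_i$ and $\tau_i=a_i/\sqrt{r_i}$. By \eqref{contra}, $\max_i\tau_i\to0$ as $n\to\infty$. Let $w$ have law $\nu$, let $\eta$ be an independent standard Gaussian vector, and define
\[
O=w+\sum_{i=1}^m\tau_i\sum_{s\in I_i}\eta_s(\mathbf e_s-\mathbf e_{s+4r_i}).
\]
Let $(w',\eta')$ be a conditionally independent copy of $(w,\eta)$ given $O$, and put $\Delta=w'-w$. For $B\subset\bigcup_iI_i$, exchanging $\eta_s$ and $\eta'_s$ for $s\in B$, with $O$ fixed, turns $(w,w')$ into a pair $(w^B,w'^B)$. We say that $B$ is \emph{admissible} if both $w^B$ and $w'^B$ belong to $\K$.

\begin{lemma}\label{swap}
The exchange on $B$ preserves the restriction of $P$ to the event that $B$ is admissible. Moreover, for $y\ge0$,
\[
P\big(B\text{ is not admissible},\ w^B\in\K(y),\ w'^B\in\K(y)\big)\le3\,\mu\cdot y .
\]
\end{lemma}

\begin{proof}
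Given $O$, the law of $\eta$ is a product measure $\mathsf m$ conditioned on $\{w\in\K\}$. Here $\mathsf m$ is the conditional law that $\eta$ would have if $w$ had law $\pi$. The exchange preserves $\mathsf m\otimes\mathsf m$, which gives the first claim. With $R=\mathsf m(w\in\K(y))/\mathsf m(w\in\K)$, it also bounds the conditional probability of the displayed event by $\min(1,R^2-1)\le3\log R$. Finally $ER\le\pi(\K(y))/\pi(\K)$, and we conclude by Jensen's inequality and \eqref{load}.
\end{proof}

We say that $J_i$ is \emph{tame} if $|\Delta(B)|\le\beta a_i$ for all intervals $B\subset I_i$.

\begin{lemma}\label{move}
There are absolute constants $\beta,c_0>0$ such that, for $\alpha$ small and $n$ large,
\[
P\big(J_i\text{ is tame and }\Delta(I_i)\le-a_i/6\big)\ge2c_0\quad\text{for every }i .
\]
\end{lemma}

\begin{proof}
We drop the index $i$. For $B\subset I$ we have $\Delta(B)=\tau(\eta(B)-\eta'(B))$, and each of $\eta,\eta'$ is a standard Gaussian vector. So $\|\Delta(B)\|_4\le3\tau|B|^{1/2}$, and by Kolmogorov's inequality $J$ is tame with probability at least $1-C\beta^{-2}$. The law of $\Delta$ is symmetric. By the Paley--Zygmund inequality, it is thus enough to prove that $E\Delta(I)^2\ge a^2/16$. We write
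\begin{equation}\label{dyad}
E\Delta(I)^2=\sum_{s\in I}E\Delta_s^2+2\sum E[\Delta(B)\Delta(B')],
\end{equation}
where the last sum runs over the dyadic subintervals of $I$, and $B,B'$ are their two halves.

Consider the map that adds $\tau(\mathbf e_s-\mathbf e_{s+4r})$ to $w$ and subtracts $1$ from $\eta_s$. It fixes $O$, and it changes the law of $(w,\eta)$ by at most $2\tau+2/5\le1/2$ in total variation. The event $\{|w_s-E(w_s|O)|<\tau/2\}$ is disjoint from its image, so its probability is at most $3/4$. Hence $E\Delta_s^2=2E\,{\rm Var}(w_s|O)\ge\tau^2/8$, and the first sum in \eqref{dyad} is at least $a^2/8$.

Next we show that $B$ is usually admissible. The exchange on $B$ does no harm to a wall that contains $J$, or misses both $B$ and $B+4r$, or is contained in one of them. Any other wall contains one of the four endpoints of $B$ and $B+4r$, and can meet these two intervals only in initial or final segments. Let $\Gamma(j)=\alpha^{-1/3}a(j/r)^{1/4}$. Below, sums over $j$ run over the powers of $2$ up to $|B|$. By Kolmogorov's inequality, outside an event of probability
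\[
C\sum_j\tau^2j/\Gamma(j)^2\le C\alpha^{2/3}(|B|/r)^{1/2},
\]
every initial or final segment $B''$ of $B$ satisfies $|\Delta(B'')|\le\Gamma(|B''|)$. Then $w^B,w'^B\in\K(y)$, where $y_e=2\Gamma(|e|\wedge|B|)$ for the remaining walls and $y_e=0$ otherwise.

A wall of length at least $j$ that contains a point $z$ contains one of the two intervals of length $\lceil j/2\rceil$ with endpoint $z$. For our four points these intervals lie in $J$. So \eqref{win} gives
\[
\mu\cdot y\le C\sum_j\Gamma(j)\,p\,(r/j)^{1/8}\le C\alpha^{2/3}(|B|/r)^{1/8}.
\]
By Lemma \ref{swap}, $B$ fails to be admissible with probability at most $C\alpha^{2/3}(|B|/r)^{1/8}$. The exchange on $B$ changes the sign of $\Delta(B)\Delta(B')$, so the admissible event contributes zero to its expectation. By H\"older's inequality,
\[
|E[\Delta(B)\Delta(B')]|\le C\tau^2|B|\,\alpha^{1/3}(|B|/r)^{1/16}.
\]
The last sum in \eqref{dyad} is therefore at most $C\alpha^{1/3}a^2$ in absolute value, which is enough for small $\alpha$.
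\end{proof}

\begin{proof}[Proof of Proposition \ref{crit}]
We first exchange many windows at once. Identify a set $S\subset\{1,\dots,m\}$ with $\bigcup_{i\in S}I_i$. Let $\Delta^i$ be the restriction of $\Delta$ to $I_i\cup(I_i+4r_i)$. Then
\[
w^S=w+\sum_{i\in S}\Delta^i,\qquad w'^S=w'-\sum_{i\in S}\Delta^i .
\]
We have $\Delta^i(e)=0$ unless $e$ cuts $J_i$, and $|\Delta^i(e)|\le2\beta a_i$ if $J_i$ is tame.

Say that $j$ is \emph{blocked} if it is the largest element of a minimal non-admissible set $S$ all of whose windows are tame. By minimality, a wall violated by $w^S$ or $w'^S$ cuts every window of $S$, and is violated by at most $2\beta a_j$. If $\min S=i<j$, this wall belongs to $E_{ij}$, and there are at most $2^{j-i}$ such sets $S$. If $S=\{j\}$, the wall must cut another window as well, since otherwise the exchange only swaps $w(e)$ and $w'(e)$. These last walls have total mass at most $Cp_j$, by \eqref{core} and Lemma \ref{nest}. Lemmas \ref{nest} and \ref{swap} now give
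\[
P(j\text{ is blocked})\le C\beta a_jp_j=C\beta\alpha\le c_0,
\]
once $\alpha$ is fixed small enough.

Let $S^*$ be the set of those $i$ that are not blocked and for which the event of Lemma \ref{move} occurs. It contains no minimal non-admissible set, so it is admissible. Since $E|S^*|\ge c_0m$, we have $P(|S^*|\ge c_0m/2)\ge c_0/2$. Hence there is a deterministic $S$ with $|S|\ge c_0m/2$ such that $\mathcal E=\{S^*=S\}$ satisfies
\begin{equation}\label{PE}
P(\mathcal E)\ge c_02^{-m-1}.
\end{equation}

Choose $b$ with $b$ and $b+1$ in the core of $J_m$. Write $w_-$ for the first $b$ coordinates of $w$. For the walls that contain $b$ and $b+1$, put
\[
y_e=\sum_{i\in S}a_i\Big(-\frac16{\bf1}_{\{e\supset J_i\}}+\beta\,{\bf1}_{\{e\text{ cuts }J_i\}}\Big),
\]
and put $y_e=0$ for the other walls. On $\mathcal E$, for every wall containing $b$ and $b+1$, the sum over $e\cap[1,b]$ increases by at most $y_e$ when $w_-$ is replaced by $w^S_-$. By \eqref{core}, for small $\zeta$,
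\begin{equation}\label{gain}
\mu\cdot y\le\sum_{i\in S}a_i\Big(-\frac{p_i}{6\zeta}+C\beta p_i\Big)\le-\frac{c_0\alpha m}{24\zeta}.
\end{equation}

Define $\psi_y(w_-)=\pi\{w_+:\ (w_-,w_+)\in\K(y)\}$ and $\psi=\psi_0$. The law of $w_-$ is $\psi\,d\pi/\pi(\K)$, and $\psi\le\pi(\K_+)$. On $\mathcal E$ we have $\psi(w_-^S)\le\psi_y(w_-)$. So by \eqref{load},
\[
E[{\bf1}_{\mathcal E}\,\psi(w^S_-)]\le\pi(\K_+)\,E\Big[\frac{\psi_y(w_-)}{\psi(w_-)}\Big]\le\pi(\K_+)\,e^{\mu\cdot y}.
\]
On the other hand, $S$ is admissible on $\mathcal E$, and Lemma \ref{swap} gives
\[
E[{\bf1}_{\mathcal E}/\psi(w_-^S)]\le E[1/\psi(w_-)]\le\pi(\K_-)/\pi(\K).
\]
By the Cauchy--Schwarz inequality and (ii), $P(\mathcal E)^2\le2n^\kappa e^{\mu\cdot y}$. As $m$ is of order $\log n$, this contradicts \eqref{PE} and \eqref{gain} if $\zeta$ is small in terms of $\kappa$ and $n$ is large.
\end{proof}

We now return to the action.

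\begin{corollary}\label{lower}
There is $\chi\in(0,1/2)$ such that $\rho(n)/n^\chi\to\infty$.
\end{corollary}

\begin{proof}
Let $\zeta$ be given by Proposition \ref{crit} for $\kappa=d+4$. Let $q=\lceil16(d+2)/\zeta\rceil$, and let $U$ have the density $\varphi(u)=(q+1)(1-u)^q$ on $[0,1]$. Extend $f$ by $0$ and put $f_\delta(z)=\inf_{[z,z+\delta]}f$. The convolution of $f_\delta$ with the law of $\delta U$ is at most $f$. We may therefore realize the sites as the union of two independent Poisson families. The \emph{active} sites have marks $z+\delta U$, where the $U$'s are i.i.d.\ and independent of all the rest. The \emph{inactive} sites have spatial intensity $\iota=\int(f-f_\delta)$, which tends to $0$ with $\delta$.

The geodesic from $(0,0)$ to $(n,0)$ has nonnegative action. So its kinetic energy is at most $n$, and it stays in $[-2n,2n]^d$. With probability tending to $1$, this box contains at most $n^{d+2}$ sites at times in $(0,n)$, and by \eqref{mcd} the geodesic visits at least $\lambda n/2$ of them.

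Let $j=\lceil\lambda n/4\rceil$. Sum $\exp(-\text{kinetic energy})$ over the piecewise straight paths from $(0,0)$ through $j$ inactive sites before time $n$, stopped at the last one. The sum has expectation at most $2^n\iota^j(2\pi n/j)^{jd/2}$. We fix $\delta$ so small that this is $o(e^{-n})$. Then, with probability tending to $1$, the geodesic visits at least $\lambda n/5$ active sites.

Condition on everything except the $U$'s, and keep only the sites in the box. Consider a path $\gamma$ given by a sequence of sites, and let $w$ be the vector of the $U$'s of its active sites. The path $\gamma$ is the geodesic if and only if none of its portions is beaten by a detour through other sites. Given the other $U$'s, this condition is either void of solutions or of the form $w\in\K$. So, given the geodesic and the $U$'s off it, $w$ has a law $\nu$ as above, and $X_n-\delta W$ is a constant.

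We have $(1-\varphi(w_s+u)/\varphi(w_s))_+\le qu/(1-w_s)$. So (i) holds with $M$ equal to the conditional expectation of $q\max(1-U)^{-1}$, the maximum being over the active sites. Since
\[
EM\le q\big((q+1)n^{d+2}\big)^{1/q}\le Cn^{\zeta/16},
\]
we have $M\le n^{\zeta/8}$ with probability tending to $1$.

For (ii), let $\K_\pm$ be the two projections of the part of $\K$ in the unit cube. If $w\in\K_-\times\K_+$, then $\gamma$ is a geodesic up to its $b$th active site, and also from that site on. Each site is the junction of at most one such pair $(\gamma,b)$. Hence
\[
\sum_{\gamma,b}E\,\pi(\K_-\times\K_+)\le n^{d+2}.
\]
Given the $U$'s off it, $\gamma$ is the geodesic with probability $\pi(\K)$. So the probability that the geodesic has $\pi(\K_-\times\K_+)>n^{d+3}\pi(\K)$ for some $b$ is at most $1/n$.

Thus, with probability tending to $1$, Proposition \ref{crit} applies and bounds the conditional density of $X_n$ by $Cn^{-3\zeta/8}$. It follows that $P(|X_n|\le n^{\zeta/4})\to0$, and we may take $\chi=\zeta/8$.
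\end{proof}

\section{The case $v=0$}

In this section we prove that geodesics of slope $0$ coalesce.

\subsection{Regular scales}

We call an integer $t$ a \emph{regular scale} if
\[
\rho(s)\le\sigma(s):=\rho(t)\max\{(s/t)^\chi,(s/t)^{3/4}\}\quad\text{for all }s\ge1 .
\]
There are arbitrarily large regular scales. Indeed, by Corollary \ref{lower} there are arbitrarily large $t_0$ at which $\rho(s)s^{-\chi}$ attains its maximum over $s\le t_0$. By \eqref{upper}, $\rho(s)s^{-3/4}$ attains its maximum over $s\ge t_0$ at some $t$, and this $t$ is regular.

From now on $t$ is a regular scale, $\sigma=\sigma(t)=\rho(t)$ and $\ell(s)=\sqrt{s\sigma(s)}$. No constant depends on $t$. Note that $\sigma(s)\ge\rho(1)>0$ for $s\ge1$, and that $\sigma\to\infty$ as $t\to\infty$. Taking $n=s$ in \eqref{Glow} gives
\begin{equation}\label{Gup}
G\big(1/\sigma(3s)\big)\le C/s,\quad s\ge1 .
\end{equation}

\begin{lemma}\label{unif}
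For $s\ge1$, $A\ge0$ and $0<\eta\le1$, with probability at least $1-C\eta^{-d}e^{-cA}$,
\begin{equation}\label{U}
|\hL(0,x;s,y)|\le A\sigma(s)+\eta\,\frac{|x|^2+|y|^2}{s}\quad\text{for all }x,y\in\R^d .
\end{equation}
\end{lemma}

\begin{proof}
It suffices to show that, for cubes $Q,Q'$ of side $\ell(s)$,
\[
P\Big(\sup_{x\in Q,\,y\in Q'}|\hL(0,x;s,y)|>A\sigma(s)\Big)\le Ce^{-cA},
\]
and then to sum over the pairs of cubes of a tiling. The upper deviations are controlled by \eqref{sup} with $n=s$ and $\theta=1/\sigma(3s)$.

For the lower deviations, let $N_s=\sup_{y\in Q}(-\hL(0,0;s,y))$. By shear invariance, its law does not depend on the position of $Q$. Put $\xi_s=\sigma(s)\log Ee^{N_s/\sigma(s)}$, so that $\xi_1=\lambda$. For $s\ge2$ let $s'=\lfloor s/2\rfloor$. Center $Q$ at $0$, cover it by at most $C$ cubes of side $\ell(s')$, and apply \eqref{three} at the point $(s-s',0)$. This bounds $N_s$ by $C\sigma(s)-X_{s-s'}$ plus the maximum of at most $C$ variables. Each of these is distributed as $N_{s'}$ and is independent of $X_{s-s'}$. By Jensen's inequality,
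\[
\xi_s\le C\sigma(s)+\xi_{s'} .
\]
Since $\sigma(s')\le2^{-\chi}\sigma(s)$, we obtain $\xi_s\le C\sigma(s)$. By time reversal, the same bound holds when the starting point varies and the endpoint is fixed. When both vary, center the two cubes at $0$ and apply \eqref{three} at $(s',0)$.
\end{proof}

We next show that a long geodesic of small slope stays close to its endpoint.

\begin{lemma}\label{straight}
Let $s\ge t$ and $A\ge1$. The following holds on an event of probability at least $1-Ce^{-cA}$ that depends only on the kicks at negative times. Let $J\ge0$, and let $\gamma$ be a geodesic on $[-2^Js,0]$ with $|\gamma_{-2^Js}-\gamma_0|\le2^J\ell(s)$. Then for every $z\in\R^d$,
\[
L(-s,\gamma_{-s};0,\gamma_0)-L(-s,\gamma_{-s};0,z)\le C_*\frac{|\gamma_0|^2+|z|^2}{s}+C_*A\sigma(s),
\]
where $C_*$ depends only on $d$ and $f$.
\end{lemma}

\begin{proof}
Let $s_j=2^js$, $\eta_j=4^{-j}\eta$ and $A_j=A+C_0j$, where $\eta$ is a small constant and $C_0$ a large one. We require \eqref{U}, with parameters $A_j,\eta_j$, on the time intervals $[-s_j,0]$ and $[-2s_j,-s_j]$ for all $j\ge0$. This has the stated probability.

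Put $b_j=|\gamma_{-s_j}-\gamma_0|/s_j$. Apply \eqref{three} to the points of $\gamma$ at times $-s_{j+1},-s_j,0$. The middle point is at distance at least $s_j(b_j-b_{j+1})$ from the chord, so for $j<J$
\[
b_j\le b_{j+1}+C\sqrt{A_j\sigma(s_j)/s_j}+C\sqrt{\eta_j}\,\big(|\gamma_0|/s+b_j+b_{j+1}\big).
\]
We have $\sigma(s_j)/s_j=2^{-j/4}\sigma(s)/s$ and $b_J\le\ell(s)/s$. Summing over $j$, and taking $\eta$ small enough to absorb $\max_jb_j$, we find
\[
|\gamma_{-s}|\le C\big(|\gamma_0|+\sqrt A\,\ell(s)\big).
\]
The difference in the statement is at most $|\gamma_{-s}-z|^2/2s$ plus two values of $|\hL|$, which \eqref{U} controls.
\end{proof}

\subsection{The upper tail}

The scale $\sigma$ measures both tails of $X_t$, and could a priori come from the lower tail alone. The next proposition excludes this.

\begin{proposition}\label{tail}
There is a constant $K$ such that $G(K/\sigma)\ge1/(Kt)$ for every sufficiently large regular scale $t$.
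\end{proposition}

\begin{proof}
We take $K$ large, then $t$ large, and suppose that the inequality fails. No constant below depends on $K$. With $\theta=K/2\sigma\le1$, we have
\begin{equation}\label{flat}
\Lambda_n(\theta)\le1,\quad\Lambda_n(2\theta)\le1,\qquad n\le Kt .
\end{equation}

We first show that short blocks are often bad. Split $[0,t]$ into a bounded number of intervals of length at most $2^{-1/\chi}t$. Superadditivity and regularity give $Ee^{-2X_t/\sigma}\le C$. By \eqref{flat}, $Ee^{2|X_t|/\sigma}\le C$ as well. Since $Ee^{|X_t|/\sigma}=2$, it follows that $P(|X_t|\ge\sigma/4)\ge c$. Moreover $P(X_t\ge\sigma/4)\le e^{1-K/4}$. Hence $P(X_t\le-\sigma/4)\ge2c_1$ for a constant $c_1>0$.

Let $s=\lfloor\delta t\rfloor$ and $n=t-2s$, and let $Q$ be the cube of side $\ell(s)$ centered at $0$. Say that the block $[in,(i+1)n]$ is \emph{bad} if
\[
\sup_{x,y\in Q}\hL(in,x;(i+1)n,y)\le-\sigma/8 .
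\]
The last three terms of \eqref{ext} are at most $C\delta^\chi\sigma$ in $L^1$. So for a small constant $\delta$, a block is bad with probability at least $c_1$. Distinct blocks are independent.

Now let $k=\lceil(\log K)^2\rceil$, $N=kn$ and $s_1=\lfloor(2/K)^{1/\chi}t\rfloor$, so that $\theta D(s_1)\le1$. Put $\kappa=\theta^{-1}\log K\ge1$. From \eqref{Glow} and $G\ge0$ we get $Ee^{\theta X_N}\ge K^{-C}$. By \eqref{flat} and the Paley--Zygmund inequality, for some constant $C_1$,
\begin{equation}\label{ev1}
P(X_N\ge-C_1\kappa)\ge2K^{-C_1}.
\end{equation}
Next apply \eqref{sup} with $s_1$, and with cubes of side $\sqrt{s_1/\theta}$. Summing over pairs of cubes and using \eqref{flat}, we find a constant $C_2$ such that, with probability at least $1-K^{-C_1}$,
\begin{equation}\label{ev2}
\hL(in,x;jn,y)\le C_2\kappa+\frac{|x|^2+|y|^2}{4N}\quad\text{for all }x,y\text{ and all }0\le i<j\le k .
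\end{equation}

Suppose that both events occur, and let $x_i$ be the position at time $in$ of the geodesic from $(0,0)$ to $(N,0)$. By \eqref{three} and \eqref{ev2}, $|x_i|^2\le CN\kappa$. So $x_i\in Q$ if $K$ is large. Furthermore
\[
-C_1\kappa\le X_N\le\sum_{i<k}\big(\hL(in,x_i;(i+1)n,x_{i+1})+1\big),
\]
and each term of the sum is at most $C\kappa$. Each value of $\hL$ in it is therefore at least $-Ck\kappa>-\sigma/8$, and none of the $k$ blocks is bad. We conclude that $K^{-C_1}\le(1-c_1)^k$, which is false for large $K$.
\end{proof}

\subsection{Bottlenecks}

We define the \emph{score} of a path $\gamma$ on $[0,n]$ by
\[
\mathcal S(\gamma)=\mathcal A(\gamma)-\lambda n+\frac{|\gamma_0|^2}{50n}-\frac{|\gamma_n|^2}{5n}.
\]
The last two terms will account for what the path does before and after $[0,n]$. Let $\mathcal B(n,A)$ be the event that any two paths with score larger than $X_n-A\sigma(n)$ visit a common site at a time in $(0,n)$. It depends only on the kicks at those times.

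\begin{proposition}\label{neck}
For every $A$ there are an integer $k\ge3$ and $p>0$ such that $P(\mathcal B(kt,A))\ge p$ for every sufficiently large regular scale $t$.
\end{proposition}

\begin{proof}
Let $g(\theta)=G(\theta)/\theta$. By Proposition \ref{tail}, $g(K/\sigma)\ge\sigma/(K^2t)$. By \eqref{Gup}, $g(1/\sigma(3jt))\le Cj^{-1/4}\sigma/t$, which is less than half of the previous bound for a suitable constant $j$. So one of the boundedly many numbers $(2/3)^iK/\sigma$ between these two points is a $\theta$ such that
\begin{equation}\label{gap}
c\le\theta\sigma\le K,\qquad g(\theta)-g(2\theta/3)\ge c\sigma/t .
\end{equation}
By \eqref{Gup} again, $G(2\theta)\le C/t$.

Let $n=kt$. Let $Y$ be the supremum of the scores. Let $Z$ be the supremum of $\min(\mathcal S(\gamma),\mathcal S(\gamma'))$ over pairs of paths with no common site at times in $(0,n)$. We have
\[
Y\le\sup_{x,y}\big\{\hL(0,x;n,y)-c(|x|^2+|y|^2)/n\big\}.
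\]
Apply \eqref{sup} with $s=t$ and cubes of side $\ell(t)$, and sum over pairs of cubes. This gives
\[
Ee^{2\theta Y/3}\le Ck^de^{nG(2\theta/3)}.
\]

The BK inequality for marked Poisson processes \cite{vdB} states that an increasing event of probability $q$ is realized by two disjoint sets of points with probability at most $q^2$. We apply it in bounded boxes and let the boxes increase, to obtain $P(Z>a)\le P(Y>a)^2$ for all $a$. With Markov's inequality and \eqref{gap}, this yields
\[
Ee^{\theta Z}\le4\big(Ee^{2\theta Y/3}\big)^{3/2}\le\exp\big(nG(\theta)-ck+C\log k\big).
\]
On the other hand, \eqref{Glow} with $s=t$ gives
\[
Ee^{\theta X_n}\ge\exp\big(nG(\theta)-C\log k\big)\ge k^{-C}.
\]
Outside $\mathcal B=\mathcal B(n,A)$ we have $X_n\le Z+A\sigma(n)$, and $\theta\sigma(n)\le Kk^{3/4}$. So if $k$ is large in terms of $A$,
\[
E[e^{\theta X_n}{\bf1}_{\mathcal B^c}]\le e^{AKk^{3/4}}Ee^{\theta Z}\le\tfrac12Ee^{\theta X_n}.
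\]
By the Cauchy--Schwarz inequality,
\[
\tfrac14k^{-2C}\le P(\mathcal B)\,Ee^{2\theta X_n}\le P(\mathcal B)\,e^{nG(2\theta)}\le P(\mathcal B)\,e^{Ck}.\qedhere
\]
\end{proof}

\subsection{Coalescence}

Let $\mathcal G(R,\eps,T_0)$ be the set of geodesics $\gamma$ on some interval $[-T,0]$ with $T\ge T_0$, such that $|\gamma_0|\le R$ and $\max_j|\gamma_j|\le\eps T$. We can now prove the main result of this section.

\begin{theorem}\label{coal}
Almost surely, for every $R>0$ there are $\eps>0$, $T_0$ and a site $(k,z)$ with $k<-R$, such that every geodesic of $\mathcal G(R,\eps,T_0)$ visits $(k,z)$.
\end{theorem}

\begin{proof}
Fix $A\ge1$ and an integer $M\ge50C_*$. For a regular scale $t$ and $n\ge t$, let $\mathcal R(n)$ be the intersection of two events:
\begin{itemize}
\item the event of Lemma \ref{straight} for $s=Mn$, translated in time so as to end at $-2n$;
\item the event \eqref{U} on the time interval $[-n,0]$, with $\eta=1/100$.
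\end{itemize}
It has probability at least $1-Ce^{-cA}$, and it does not depend on the kicks at times in $(-2n,-n)$.

Suppose that $\mathcal R(n)$ occurs and that $\ell(n)\ge R$. Let $\gamma\in\mathcal G(R,\eps,T_0)$, and write
\[
x=\gamma_{-2n-s},\quad y=\gamma_{-2n},\quad y'=\gamma_{-n}.
\]
If $\eps$ is small and $T_0$ is large in terms of $n$, Lemma \ref{straight} applies to $\gamma$ on $[-2n-2^Js,-2n]$, where $J$ is the largest integer with $2n+2^Js\le T$. It gives
\[
L(-2n-s,x;-2n,y)-L(-2n-s,x;-2n,0)\le\frac{|y|^2}{50n}+CA\sigma(n).
\]
From \eqref{U} and $|y'-\gamma_0|^2\ge\frac12|y'|^2-|\gamma_0|^2$, we also get
\[
L(-n,y';0,\gamma_0)-L(-n,0;0,\gamma_0)\le-\frac{|y'|^2}{5n}+CA\sigma(n).
\]
Compare $\gamma$ with the best path from $(-2n-s,x)$ to $(0,\gamma_0)$ through $(-2n,0)$ and $(-n,0)$. We see that the part of $\gamma$ in $[-2n,-n]$ has score larger than $\hL(-2n,0;-n,0)-C'A\sigma(n)$, for a constant $C'$.

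Let $\mathcal B(n)$ be the event $\mathcal B(n,C'A)$ translated to $[-2n,-n]$. We have shown that on $\mathcal R(n)\cap\mathcal B(n)$, any two geodesics of $\mathcal G(R,\eps,T_0)$ share a site at a time in $(-2n,-n)$.

Take $k$ and $p$ from Proposition \ref{neck} for $C'A$. Choose large regular scales $t_i$ with $t_{i+1}\ge2t_i$, and put $n_i=kt_i$. The events $\mathcal B_i=\mathcal B(n_i)$ are independent, with probabilities $p_i\ge p$. Each $\mathcal B_i$ is also independent of $\mathcal R_i=\mathcal R(n_i)$. Consider
\[
F_m=\sum_{i\le m}{\bf1}_{\mathcal B_i\setminus\mathcal R_i}\Big/\sum_{i\le m}p_i .
\]
Then $EF_m\le Ce^{-cA}$. By the law of large numbers, $F_m\to1$ a.s.\ on the event that only finitely many $\mathcal B_i\cap\mathcal R_i$ occur. By Fatou's lemma, this event has probability at most $Ce^{-cA}$.

Outside it, given $R$, choose three indices for which $\mathcal B_i\cap\mathcal R_i$ occurs, with $n_i\ge R$ and $\ell(n_i)\ge R$. Choose $\eps$ and $T_0$ suitable for all three. Any two geodesics of $\mathcal G(R,\eps,T_0)$ share a site in each of the three slabs. Since the geodesic between two sites is unique, they all coincide throughout the middle slab, where they visit at least one site. It remains to let $A\to\infty$.
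\end{proof}

\section{The case of an arbitrary slope}

For $v\in\R^d$, let $\mathbb H_v$ be the set of continuous functions $g$ with $g(0)=0$ and $g(x)=v\cdot x+o(|x|)$ as $|x|\to\infty$. The profiles $h(k,\cdot)-h(k,0)$ of a solution of \eqref{step} form a Markov chain on $\mathbb H_v$. We say that a sequence of continuous functions $g_T$, indexed by integers $T\to\infty$, \emph{has slope} $v$ if
\[
\sup_x\frac{|g_T(x)-v\cdot x|}{T+|x|}\to0 .
\]
A constant sequence in $\mathbb H_v$ is an example.

\begin{theorem}\label{main}
Let $d\ge1$ and $v\in\R^d$. There are random functions $H_v(k,\cdot)\in\mathbb H_v$, $k\in\Z$, with $H_v(k,\cdot)$ measurable with respect to $(V_j)_{j<k}$, such that the following hold.
\begin{itemize}
\item[(i)] Almost surely $H_v$ solves \eqref{step}, up to an additive constant at each time. Its spatial increments are stationary in space and time.
\item[(ii)] Almost surely, for every sequence $g_T$ with slope $v$, every $k$ and every $R$, the solution $h^T$ with $h^T(-T,\cdot)=g_T$ satisfies
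\[
h^T(k,x)-h^T(k,0)=H_v(k,x),\quad|x|\le R,
\]
for all sufficiently large $T$.
\item[(iii)] The law of $H_v(0,\cdot)$ is the only invariant probability measure on $\mathbb H_v$. Every solution defined at all times, whose profiles belong to $\mathbb H_v$ and have a law independent of time, has profiles a.s.\ equal to $H_v$.
\end{itemize}
\end{theorem}

\begin{proof}
A function $h$ solves \eqref{step} if and only if
\[
h(k,x-kv)-v\cdot(x-kv)-\tfrac12|v|^2k
\]
solves it with the kicks $V_k(x-kv)$, which have the same law. Up to additive constants, this turns sequences with slope $v$ into sequences with slope $0$. So we may assume $v=0$.

Fix one regular scale. By Lemma \ref{unif} with $A=(\log T)^2$ and $\eta=T^{-2}$, and the Borel--Cantelli lemma, a.s.\ for all large $T$
\begin{equation}\label{Q}
|\hL(s,x;s',y)|\le T^{4/5}+T^{-2}(|x|^2+|y|^2)\quad\text{for all }x,y\text{ and }-T\le s<s'\le0 .
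\end{equation}
Let $g_T$ have slope $0$, and let $|y|\le R$. For large $T$, the supremum in \eqref{LO} defining $h^T(0,y)$ is attained at some $x$. Comparing $x$ with $y$ and using \eqref{Q}, we find $|x|=o(T)$, uniformly in $y$. By \eqref{three} and \eqref{Q}, a geodesic from $(-T,x)$ to $(0,y)$ stays within distance $o(T)$ of the origin. So for large $T$ it visits the site $(k,z)$ of Theorem \ref{coal}, and
\[
h^T(0,y)-h^T(0,0)=L(k,z;0,y)-L(k,z;0,0),\quad|y|\le R .
\]
The right side depends neither on $T$ nor on the sequence. These expressions are thus consistent as $R$ varies, and they define a continuous function $H_0(0,\cdot)$. Time shifts define $H_0(k,\cdot)$ for all $k$, and (ii) follows. The choice $g_T=0$ shows the measurability and the stationarity.

By the same argument at time $1$, the optimal paths to $(1,y)$ visit a fixed site at a negative time once $T$ is large. Their position at time $0$ therefore remains bounded as $T\to\infty$. So we may pass to the limit in \eqref{step}, which proves (i).

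We check that $H_0(0,\cdot)\in\mathbb H_0$. If $\gamma$ is an optimal path for $h^T(0,y)$, then for every $y'$
\[
h^T(0,y)-h^T(0,y')\le L(-s,\gamma_{-s};0,y)-L(-s,\gamma_{-s};0,y').
\]
For fixed $y$ and $s$, and large $T$, the path $\gamma$ meets the hypothesis of Lemma \ref{straight}. Apply this lemma with $s=2^jt$ and $A=j^2$, and use the Borel--Cantelli lemma. Then a.s., for all large $j$ and all $y$,
\[
|H_0(0,y)|\le C_*|y|^2/s+C_*j^2\sigma(s).
\]
Taking $s$ of order $|y|^{8/7}$ gives $|H_0(0,y)|=O(|y|^{6/7}\log^2|y|)$.

It remains to prove (iii). The law of $H_0(0,\cdot)$ is invariant, by (i) and because $H_0(0,\cdot)$ is independent of $V_0$. Conversely, let $g$ be independent of the kicks and have an invariant law on $\mathbb H_0$, and take $g_T=g$. The profile of $h^T$ at time $0$ has this law for every $T$, and by (ii) it converges a.s.\ to $H_0(0,\cdot)$. So the two laws agree.

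Finally, let $h$ be a solution as in the last claim, and let $g_T$ be its profile at time $-T$. Then $\sup_x|g_T(x)|/(T+|x|)\to0$ in probability, and hence a.s.\ along a subsequence. We conclude by (ii).
\end{proof}

\begin{remark}
In the language of homogenization, $H_v(k,x)-v\cdot x$ is a sublinear corrector with stationary increments, and it is the only one. Theorem \ref{coal} and a shear also show that, for fixed $v$, almost surely any two backward infinite geodesics with $\gamma_{-T}/T\to v$ coincide at all sufficiently negative times.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Al} K. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, \emph{Ann. Probab.} 25 (1997).

\bibitem{Al2} K. Alexander, Geodesics, bigeodesics, and coalescence in first passage percolation in general dimension, \emph{Electron. J. Probab.} 28 (2023).

\bibitem{Ba} Y. Bakhtin, Inviscid Burgers equation with random kick forcing in noncompact setting, \emph{Electron. J. Probab.} 21 (2016).

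\bibitem{BCK} Y. Bakhtin, E. Cator, K. Khanin, Space-time stationary solutions for the Burgers equation, \emph{J. Amer. Math. Soc.} 27 (2014).

\bibitem{BK} Y. Bakhtin, K. Khanin, On global solutions of the random Hamilton--Jacobi equations and the KPZ problem, \emph{Nonlinearity} 31 (2018).

\bibitem{BL} Y. Bakhtin, L. Li, Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation, \emph{Comm. Pure Appl. Math.} 72 (2019).

\bibitem{BHS} R. Basu, C. Hoffman, A. Sly, Nonexistence of bigeodesics in planar exponential last passage percolation, \emph{Comm. Math. Phys.} 389 (2022).

\bibitem{BSS} R. Basu, V. Sidoravicius, A. Sly, Rotationally invariant first passage percolation: concentration and scaling relations, preprint (2023).

\bibitem{vdB} J. van den Berg, A note on disjoint-occurrence inequalities for marked Poisson point processes, \emph{J. Appl. Probab.} 33 (1996).

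\bibitem{Ch} S. Chatterjee, A general method for lower bounds on fluctuations of random variables, \emph{Ann. Probab.} 47 (2019).

\bibitem{CV} F. Comets, V. Vargas, Majorizing multiplicative cascades for directed polymers in random media, \emph{ALEA} 2 (2006).

\bibitem{Du} A. Dunlap, Existence of stationary stochastic Burgers evolutions on $\R^2$ and $\R^3$, \emph{Nonlinearity} 33 (2020).

\bibitem{DGR} A. Dunlap, C. Graham, L. Ryzhik, Stationary solutions to the stochastic Burgers equation on the line, \emph{Comm. Math. Phys.} 382 (2021).

\bibitem{EKMS} W. E, K. Khanin, A. Mazel, Ya. Sinai, Invariant measures for Burgers equation with stochastic forcing, \emph{Ann. of Math.} 151 (2000).

\bibitem{El} D. Elboim, Small ball probabilities for the passage time in planar first-passage percolation, arXiv:2406.10971.

\bibitem{Eld} R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, \emph{Geom. Funct. Anal.} 23 (2013).

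\bibitem{GM} E. Gwynne, J. Miller, Confluence of geodesics in Liouville quantum gravity for $\gamma\in(0,2)$, \emph{Ann. Probab.} 48 (2020).

\bibitem{HPP} M. Hairer, \'E. Pardoux, A. Piatnitski, Random homogenisation of a highly oscillatory singular potential, \emph{Stoch. PDE Anal. Comput.} 1 (2013).

\bibitem{IK} R. Iturriaga, K. Khanin, Burgers turbulence and random Lagrangian systems, \emph{Comm. Math. Phys.} 232 (2003).

\bibitem{Ki} Y. Kifer, The Burgers equation with a random force and a general model for directed polymers in random environments, \emph{Probab. Theory Related Fields} 108 (1997).

\bibitem{McD} C. McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics}, Cambridge Univ. Press (1989).

\bibitem{Ne} C. Newman, A surface view of first-passage percolation, in \emph{Proc. ICM Z\"urich 1994}, Birkh\"auser (1995).

\bibitem{NP} C. Newman, M. Piza, Divergence of shape fluctuations in two dimensions, \emph{Ann. Probab.} 23 (1995).

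\bibitem{PP} \'E. Pardoux, A. Piatnitski, Homogenization of a singular random one-dimensional PDE with time-varying coefficients, \emph{Ann. Probab.} 40 (2012).

\bibitem{Pr} A. Pr\'ekopa, On logarithmic concave measures and functions, \emph{Acta Sci. Math. (Szeged)} 34 (1973).

\bibitem{Sh} S. Sheffield, Random surfaces, \emph{Ast\'erisque} 304 (2005).

\end{thebibliography}

\end{document}
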